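\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Optimal potentials for the Lieb--Thirring inequality]{Existence and stability of optimal potentials\\ for the Lieb--Thirring inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
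We prove that the Lieb--Thirring inequality has an optimal potential in every dimension and for every non-endpoint exponent. This potential is bounded, need not decay, and may have infinitely many bound states. It cannot be improved by any local modification, its restrictions to large balls realize the sharp constant, and it solves the self-consistent equation in which that constant appears. Every optimizing sequence has a subsequence that converges locally to such a potential after translations and dilations. As applications we show that the Aizenman--Lieb monotonicity is strict and that the finite-rank constants converge at a polynomial rate.
\end{abstract}

\maketitle

\section{Introduction}

Three questions arise for any sharp inequality: what the constant is, whether it is attained, and what the functions that almost attain it look like. For the lowest eigenvalue of the Schr\"odinger operator $H_V=-\Delta-V$ in $L^2(\R^d)$, with a given $L^p$ norm of $V\geq0$, these questions go back to Keller \cite{Ke}. Carlen, Frank and Lieb \cite{CFL} proved that in this problem the optimal potential exists, is unique up to symmetries, and is stable. In this paper we address the second and the third question for the entire negative spectrum, that is, for the inequality of Lieb and Thirring \cite{LT},
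\begin{equation}\label{eq:lt}
\Tr (H_V)_-^\gamma\leq L_{\gamma,d}\int_{\R^d}V^{\gamma+d/2}\,dx\,.
\end{equation}
Here $L_{\gamma,d}$ is the sharp constant. We refer to \cite{FLW} for background.

Let $L^{(N)}_{\gamma,d}$ be the sharp constant when only the $N$ lowest eigenvalues are kept, so that $L^{(1)}_{\gamma,d}$ is Keller's constant, and let
$$
L^{\cl}_{\gamma,d}=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+1+d/2)}
$$
be the semiclassical constant. Lieb and Thirring conjectured that $L_{\gamma,d}$ is the larger of $L^{(1)}_{\gamma,d}$ and $L^{\cl}_{\gamma,d}$. This is true for $\gamma\geq3/2$ \cite{LT,AL,LW}. It is now also known on the line \cite{HLT,RS,OAI}, in the plane for small $\gamma$ \cite{FI}, and for $\gamma\geq1$ in sufficiently high dimensions \cite{CDL}. In all these cases the optimal potential is either Keller's well or a constant.

In general neither of the two is optimal. Helffer and Robert \cite{HR} showed that $L_{\gamma,d}>L^{\cl}_{\gamma,d}$ for $\gamma<1$. Frank, Gontier and Lewin \cite{FGL1} showed that for $\gamma>\max\{0,2-d/2\}$ no nonzero potential with finitely many negative eigenvalues gives equality in \eqref{eq:lt}. In \cite{FGL3} they constructed optimizers for each $L^{(N)}_{\gamma,d}$. In \cite{FGL2} they conjectured that whenever no finite $N$ is optimal, there is an optimal potential which does not decay and is in fact periodic. To our knowledge, the existence of an optimal potential of any kind has not been proved in a single case where the constant is unknown.

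We prove existence for all non-endpoint $\gamma$ and all $d$. Since both sides of \eqref{eq:lt} may be infinite, we use the notion of a ground state from the theory of infinite particle systems \cite{BL}: a potential is optimal if no change on a bounded set improves it. We also prove a stability statement, namely that almost optimal potentials are compact up to symmetries in the local topology. In particular, the finite-rank optimizers of \cite{FGL3} have a nontrivial limit along a subsequence as $N\to\infty$.

We do not determine $L_{\gamma,d}$, and we do not prove that optimal potentials are periodic or unique. Unlike the stability theorem in \cite{CFL}, our compactness theorem comes without a rate.

The main difficulty is that an almost optimal potential may have arbitrarily many bound states, spread over arbitrarily many length scales. We overcome it by a locality theorem, proved in Section~\ref{sec:local}. It says that the effect of a local perturbation on $\Tr(H_V)_-^\gamma$ hardly depends on the potential far away, however deep the potential is there.

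\section{Main result and method of proof}

\subsection{Statement of the main result}

Throughout, $\gamma>1/2$ if $d=1$ and $\gamma>0$ if $d\geq2$. We put $p=\gamma+d/2$, so that $p>\max\{1,d/2\}$, and $L=L_{\gamma,d}$. All potentials are non-negative. For $V\in L^p(\R^d)$ let
$$
\cS[V]=\Tr(H_V)_-^\gamma\,,\qquad \cD[V]=L\int_{\R^d}V^p\,dx-\cS[V]\geq0\,.
$$
The substitution $V\mapsto b^2V(b\,\cdot+y)$ multiplies both terms of $\cD$ by $b^{2\gamma}$. We write $B_R=B(0,R)$ and $V_R=V\1_{B_R}$. Let $\cX$ be the set of potentials with
\begin{equation}\label{eq:M}
\sup_{x\in\R^d}\int_{B(x,1)}V^p\,dy\leq M\qquad\text{for some } M<\infty\,.
\end{equation}

\begin{definition}\label{def}
Let $0\leq\epsilon<L$. We call $V\in\cX$ an \emph{$\epsilon$-optimizer} if
\begin{equation}\label{eq:def}
\lim_{R\to\infty}\big(\cD[V'_R]-\cD[V_R]\big)\geq-\epsilon\int_{\R^d}|V'^p-V^p|\,dx
\end{equation}
for every $V'\in\cX$ that agrees with $V$ outside a bounded set. An \emph{optimal potential} is a $0$-optimizer that does not vanish identically. The set of optimal potentials is denoted by $\mathcal M$.
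\end{definition}

The limit in \eqref{eq:def} exists by Theorem~\ref{local} below. For $V\in\cX$ we denote by
$$
\rho_V(x)=\big(|H_V|^{\gamma-1}\1_{(-\infty,0)}(H_V)\big)(x,x)\in[0,\infty]
$$
the diagonal of the integral kernel; see Section~\ref{sec:el} for the precise definition. For $\gamma=1$ this is the density of the negative spectral projection.

\begin{theorem}[Existence of an optimal potential]\label{exist}
The set $\mathcal M$ is not empty. Every $W\in\mathcal M$ is bounded, the function $W^{(p-1)/2}$ is Lipschitz continuous, and
\begin{equation}\label{eq:el}
\gamma\,\rho_W=p\,L_{\gamma,d}\,W^{p-1}\qquad\text{on } \R^d\,.
\end{equation}
Moreover,
\begin{equation}\label{eq:attain}
\limsup_{R\to\infty}\frac{\Tr(-\Delta-W\1_{B_R})_-^\gamma}{\int_{B_R}W^p\,dx}=L_{\gamma,d}\,.
\end{equation}
\end{theorem}

\begin{theorem}[Stability]\label{main}
\begin{enumerate}
\item[(i)] Let $0<\epsilon<L$ and let $0\not\equiv V\in L^p(\R^d)$ satisfy $\cD[V]\leq\epsilon^2\int V^p$. Then there is a bounded $\epsilon$-optimizer $U\in L^p(\R^d)$ with
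$$
\int_{\R^d}|U^p-V^p|\,dx\leq\epsilon\int_{\R^d}V^p\,dx\,,\qquad
\big|\gamma\rho_U-pLU^{p-1}\big|\leq p\,\epsilon\,U^{p-1}\ \text{a.e.}
$$
\item[(ii)] Let $0\not\equiv V_n\in L^p(\R^d)$ satisfy $\cS[V_n]/\int V_n^p\to L$. Then there are $b_n>0$, $y_n\in\R^d$ and $W\in\mathcal M$ such that, along a subsequence,
$$
b_n^2\,V_n(b_n\,\cdot+y_n)\to W\qquad\text{strongly in } L^p_{\loc}(\R^d)\,.
$$
\end{enumerate}
\end{theorem}

\begin{remark}\label{usual}
Definition~\ref{def} extends the usual notion: a nonzero $V\in L^p(\R^d)$ belongs to $\mathcal M$ if and only if $\cD[V]=0$. Indeed, $\cD$ is continuous on $L^p$ by Lemma~\ref{cont}, so \eqref{eq:def} reads $\cD[V']\geq\cD[V]$. This holds if $\cD[V]=0$. Conversely, it gives $\cD[V]\leq\cD[V-V_r]\to0$ as $r\to\infty$.

Property \eqref{eq:attain} alone would not be a useful definition, since one can arrange it by placing better and better potentials far apart.
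\end{remark}

Theorem~\ref{exist} produces optimizers of a new kind in a range where the Lieb--Thirring conjecture fails. It also reduces the physically relevant case of the conjecture to a statement about bounded solutions of one equation.

\begin{corollary}\label{kind}
\begin{enumerate}
\item[(i)] Let $W\in\mathcal M$. If $p>2$, then $\1_{(-\infty,0)}(H_W)$ has infinite rank. If $\gamma<1$, then $W$ is not constant.
\item[(ii)] Either $L_{1,3}=L^{\cl}_{1,3}$, or there are $c>1/(6\pi^2)$ and a bounded, continuous, non-constant potential $W$ on $\R^3$ with $\1_{(-\infty,0)}(H_W)(x,x)=c\,W(x)^{3/2}$.
\end{enumerate}
\end{corollary}

The next two consequences concern the constants themselves. Aizenman and Lieb \cite{AL} proved that $L_{\gamma,d}/L^{\cl}_{\gamma,d}$ is non-increasing in $\gamma$.

\begin{corollary}\label{constants}
\begin{enumerate}
\item[(i)] The function $\gamma\mapsto L_{\gamma,d}/L^{\cl}_{\gamma,d}$ is strictly decreasing as long as it is larger than $1$.
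\item[(ii)] There is a constant $C_{\gamma,d}$ such that for all $N\geq2$,
$$
0\leq L_{\gamma,d}-L^{(N)}_{\gamma,d}\leq C_{\gamma,d}\,N^{-\gamma/(pd)}\ln N\,.
$$
\end{enumerate}
\end{corollary}

\subsection{Viewpoint}

The concentration-compactness method looks for a piece of an optimizing sequence that carries a positive fraction of $\int V_n^p$. No such piece need exist here, as the example of a large crystal shows. We therefore first turn the smallness of $\cD$, which holds on average, into a property that holds at every place and on every scale. This is done by Ekeland's principle \cite{Ek} in the metric $\int|U^p-V^p|$, which scales like $\cD$ and is additive over disjoint sets. Approximate optimizers, for the truncated eigenvalue sum, also play a central role in the work of Frank and Ivanisvili \cite{FI}.

We then magnify the potential around a place where it is concentrated and near which it does not concentrate on a smaller scale. After this we control the potential on a ball of radius $R_n\to\infty$ and have no uniform bound outside. This motivates the following notation. For $V_n\in L^p(\R^d)$ and $V\in\cX$ we write $V_n\rightsquigarrow V$ if $V_n\to V$ weakly in $L^p$ on every ball and there are $M<\infty$ and $R_n\to\infty$ with
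$$
\int_{B(x,1)}V_n^p\,dy\leq M\qquad\text{for } |x|\leq R_n\,.
$$
For example, $V_R\rightsquigarrow V$ as $R\to\infty$. We denote by $N(\lambda,H)$ the number of eigenvalues of $H$ less than $\lambda$.

\begin{theorem}[Locality]\label{local}
Let $V,V'\in\cX$ agree outside $B_a$.
\begin{enumerate}
\item[(i)] There is a real number $\cS[V|V']$ such that
$$
\cS[V_n]-\cS[V_n']\to\cS[V|V']
$$
whenever $V_n\rightsquigarrow V$, $V_n'\rightsquigarrow V'$ and $V_n=V_n'$ outside $B_a$.
\item[(ii)] If $V'\leq V$, then there is a $C$ such that for $0<\delta\leq1$,
$$
\limsup_{R\to\infty}\int_{-\delta}^0|\lambda|^{\gamma-1}\big(N(\lambda,H_{V_R})-N(\lambda,H_{V'_R})\big)\,d\lambda\leq C\delta^{\gamma/2}\,.
$$
\end{enumerate}
\end{theorem}

The second ingredient, proved in Section~\ref{sec:conc}, selects the place and the scale.

\begin{theorem}[Choice of a scale]\label{select}
There are $\kappa,M,C>0$, depending only on $\gamma$ and $d$, with the following property. Let $U\in L^p(\R^d)$ with $\cS[U]>0$, let $0\leq f\in L^1(\R^d)$ and let $R\geq4\sqrt d$. Then there are $b>0$ and $y\in\R^d$ such that $\tilde U=b^2U(b\,\cdot+y)$ and $\tilde f=b^{2p}f(b\,\cdot+y)$ satisfy
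$$
\int_{[-\frac12,\frac12]^d}\tilde U^p\geq\kappa\,,\qquad
\sup_{|x|\leq R/2}\int_{B(x,1)}\tilde U^p\leq M\,,\qquad
\int_{B_{R/2}}\tilde f\leq CR^{2d}\,\frac{\int f}{\cS[U]}\,.
$$
\end{theorem}

The third ingredient, proved in Section~\ref{sec:el}, is the Euler--Lagrange equation. It requires some care, since zero may lie in the spectrum and $\lambda_-^\gamma$ is not differentiable there if $\gamma\leq1$.

\begin{theorem}\label{euler}
Every $\epsilon$-optimizer $V$ is bounded and satisfies
\begin{equation}\label{eq:eleps}
p(L-\epsilon)V^{p-1}\leq\gamma\rho_V\leq p(L+\epsilon)V^{p-1}\qquad\text{a.e.}
\end{equation}
Moreover, $\sqrt{\rho_V}$ is Lipschitz continuous.
\end{theorem}

\subsection{Proof of Theorem \ref{main}}

We need the following elementary fact.

\begin{lemma}\label{cont}
The functional $\cS$ is uniformly continuous on bounded sets of $L^p(\R^d)$.
\end{lemma}

\begin{proof}
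Let $\sigma=\max\{1,\gamma\}$. On non-negative compact operators, $A\mapsto(\Tr A^\gamma)^{1/\sigma}$ is subadditive; for $\gamma<1$ this is Rotfel'd's inequality \cite{Rot}. By scaling we may assume $\|V\|_p,\|V'\|_p\leq1$. Let $\eta=\|V-V'\|_p>0$ and $V''=V'+|V'-V|/\eta$. Then $\|V''\|_p\leq2$ and
$$
(1+\eta)H_{V'}\geq H_V+\eta H_{V''}\geq-(H_V)_--\eta\,(H_{V''})_-\,.
$$
The min-max principle and \eqref{eq:lt} give $\cS[V']^{1/\sigma}\leq\cS[V]^{1/\sigma}+(2^pL\eta^\gamma)^{1/\sigma}$. The same holds with $V$ and $V'$ interchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) The non-negative functions in $L^p$ form a complete metric space with the distance $\int|U^p-V^p|$. Since $|U-V|^p\leq|U^p-V^p|$, the functional $\cD\geq0$ is continuous on this space. By Ekeland's principle there is a $U$ with $\cD[U]\leq\cD[V]$, $\int|U^p-V^p|\leq\epsilon\int V^p$ and
\begin{equation}\label{eq:ek}
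\cD[U']\geq\cD[U]-\epsilon\int_{\R^d}|U'^p-U^p|\,dx\qquad\text{for all } 0\leq U'\in L^p(\R^d)\,.
\end{equation}
By Lemma~\ref{cont}, $U$ is an $\epsilon$-optimizer. The remaining assertions follow from Theorem~\ref{euler}.

(ii) Choose positive $\epsilon_n\to0$ with $\cD[V_n]\leq\epsilon_n^2\int V_n^p$, and let $U_n$ be as in (i). For large $n$ we have $\cS[U_n]\geq\frac L2\int V_n^p$. We apply Theorem~\ref{select} to $U_n$ with $f=|U_n^p-V_n^p|$ and $R=R_n=\epsilon_n^{-1/(4d)}$. We perform the resulting translation and dilation on both $U_n$ and $V_n$, keeping the notation. This does not affect \eqref{eq:ek}. Along a subsequence, $U_n\rightsquigarrow W$ for some $W\in\cX$, and
\begin{equation}\label{eq:close}
\int_{[-\frac12,\frac12]^d}U_n^p\geq\kappa\,,\qquad\int_{B_{R_n/2}}|U_n^p-V_n^p|\leq C\epsilon_n^{1/2}\,.
\end{equation}
Let $W'\in\cX$ agree with $W$ outside $B_a$. Let $U_n'$ be equal to $W'$ in $B_a$ and to $U_n$ elsewhere. Then $U_n'\rightsquigarrow W'$, and $\int|U_n'^p-U_n^p|$ is bounded. By \eqref{eq:ek} and Theorem~\ref{local},
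\begin{equation}\label{eq:limit}
L\int_{B_a}W'^p-\cS[W'|W]\geq L\limsup_{n\to\infty}\int_{B_a}U_n^p\,.
\end{equation}
The choice $W'=W$ shows that $\limsup\|U_n\|_{L^p(B_a)}\leq\|W\|_{L^p(B_a)}$ for every $a$. By uniform convexity, $U_n\to W$ strongly in $L^p_{\loc}$. By \eqref{eq:close}, $W\not\equiv0$ and also $V_n\to W$ in $L^p_{\loc}$. Finally, \eqref{eq:limit} is now \eqref{eq:def} with $\epsilon=0$, so $W\in\mathcal M$.
\end{proof}

Together with Theorem~\ref{euler}, this proves Theorem~\ref{exist} except for \eqref{eq:attain}. That assertion and the two corollaries are proved in Section~\ref{sec:balls}.

\section{Locality of the eigenvalue sum}\label{sec:local}

We use two known devices. One is finite propagation speed as a tool for functions of an elliptic operator \cite{CGT}. The other is the $L^q$ bound on the spectral shift function in terms of singular values \cite{CHN,HS}, which was applied to differences of semigroups in \cite{HKNSV}. We apply it instead to a monotone function of the operator that has finite range. The resulting bound is then independent of the potential far away.

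\subsection{Functions of finite range}

For $T>0$ let $\cE_T$ be the set of functions
$$
h(s)=\int_\R\hat h(t)\cos(t\sqrt s)\,dt\,,\qquad s\in\R\,,
$$
where $\hat h$ is smooth, real, even and supported in $[-T,T]$. Such an $h$ is entire. Both $h$ and $h'$ decrease faster than any power as $s\to+\infty$ and are $O(e^{T\sqrt{|s|}})$ as $s\to-\infty$. The functions $k\mapsto h(k^2)$, $h\in\bigcup_T\cE_T$, are dense among the real even Schwartz functions.

\begin{lemma}\label{g}
There is a positive $g\in\cE_1$ such that $\varphi=-g'$ is positive on $\R$ and $\varphi(s)\geq c\,e^{\sqrt{|s|}/2}$ for $s\leq0$, with some $c>0$.
\end{lemma}

\begin{proof}
Let $\psi$ be smooth and even, positive on $(-\frac12,\frac12)$ and zero elsewhere. Define $\varphi\in\cE_1$ by $\hat\varphi(t)=(\psi*\psi)(t)e^{-t^2}$. Then $\varphi(k^2)$ is the convolution of a nonzero, non-negative function with a Gaussian, and hence positive. The bound for $s\leq0$ holds because $\hat\varphi>0$ on $(-1,1)$.

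Put $g(s)=\int_s^\infty\varphi$. The function $G(k)=g(k^2)$ is an even Schwartz function with $G'(k)=-2k\varphi(k^2)$, so its Fourier transform is supported in $[-1,1]$. Thus $g$ agrees with an element of $\cE_1$ on $[0,\infty)$, and by analyticity on $\R$.
\end{proof}

For a ball $\Omega$ let $H_{V,\Omega}$ be the operator $-\Delta-V$ in $L^2(\Omega)$ with Dirichlet boundary conditions. By Sobolev's inequality there is an $E=E(M)\geq1$ such that \eqref{eq:M} implies $H_V+E\geq-\frac12\Delta+1$. Under \eqref{eq:M} the eigenvalues in a ball therefore satisfy
\begin{equation}\label{eq:weyl}
\lambda_k(H_{V,B_r}+E)\geq1+c\,k^{2/d}r^{-2}\,.
\end{equation}

We recall the finite propagation speed for the wave equation. Let $A$ be $H_V+E$ or $H_{V,\Omega}+E$, for any $V\in\cX$; it need not be positive. Then $\cos(t\sqrt A)u$ is supported within distance $|t|$ of the support of $u$, and it depends only on the potential and the domain in a neighborhood of that region. For bounded $V$ this is the usual energy estimate. The general case follows by approximating $V$ by $\min\{V,j\}$, since these operators are uniformly bounded below and converge in the strong resolvent sense. In particular, for $h\in\cE_T$,
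\begin{equation}\label{eq:fps}
\1_{B_\varrho}\,h(A)\,\1_{B_\varrho}=\1_{B_\varrho}\,h(H_{V,B_r}+E)\,\1_{B_\varrho}\qquad\text{if } r>\varrho+T \text{ and } B_r\subset\Omega\,.
\end{equation}

\subsection{Proof of Theorem \ref{local}}

Comparing both $V_n$ and $V_n'$ with $V_n\1_{B_a^c}$, we may assume that $V_n'\leq V_n$. The potentials $V_n\1_{B_{R_n}}$ satisfy \eqref{eq:M}, and we fix $E$ accordingly.

For $\lambda<0$ and $U\in L^p$, the number $N(\lambda,H_{U,\Omega})$ increases to $N(\lambda,H_U)$ as $\Omega$ increases to $\R^d$. Hence there are balls $\Omega_n\supset B_{R_n}$ such that
$$
\xi_n(\lambda)=N(\lambda,H_{V_n,\Omega_n})-N(\lambda,H_{V_n',\Omega_n})\geq0\,,\qquad\lambda\in\R\,,
$$
satisfies
\begin{equation}\label{eq:box}
\int_{-\infty}^0|\lambda|^{\gamma-1}\big|N(\lambda,H_{V_n})-N(\lambda,H_{V_n'})-\xi_n(\lambda)\big|\,d\lambda\to0\,.
\end{equation}
We write $A_n=H_{V_n,\Omega_n}+E$ and $A_{n,r}=H_{V_n,B_r}+E$, and similarly with primes. Constants below depend only on $\gamma$, $d$, $M$ and $a$, and $n$ is large.

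\emph{Step 1. An exact identity.} Let $h\in\cE_T$ and $a+2T+2\leq r\leq R_n$. A wave starting outside $B_\varrho$, $\varrho=a+T+1$, does not reach $B_a$ in time $T$. Hence $h(A_n)-h(A_n')$ annihilates functions supported outside $B_\varrho$. Being self-adjoint, it is unchanged by multiplication with $\1_{B_\varrho}$ on both sides. The same is true of $h(A_{n,r})-h(A'_{n,r})$. By \eqref{eq:fps},
\begin{equation}\label{eq:exact}
h(A_n)-h(A_n')=\big(h(A_{n,r})-h(A'_{n,r})\big)\oplus0\,.
\end{equation}
Each of the four operators is of trace class, and so
\begin{equation}\label{eq:trace}
-\int_\R h'(\lambda+E)\,\xi_n(\lambda)\,d\lambda=\Tr h(A_{n,r})-\Tr h(A'_{n,r})\,.
\end{equation}

\emph{Step 2. Large $|\lambda|$.} We take $h(s)=g(T^2s)$, which belongs to $\cE_T$. By \eqref{eq:trace} and \eqref{eq:weyl},
$$
T^2\int_\R\varphi\big(T^2(\lambda+E)\big)\,\xi_n(\lambda)\,d\lambda\leq\sum_{k\geq1}g\big(T^2+c\,k^{2/d}T^2r^{-2}\big)\,.
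$$
For $T\leq1$ we choose $r=a+4$, and the right side is at most $CT^{-d}$. With $\Lambda=T^{-2}$ this gives
\begin{equation}\label{eq:high}
\int_{-E}^{-E+\Lambda}\xi_n\,d\lambda\leq C\Lambda^{1+d/2}\qquad\text{for all }\Lambda\geq1\,.
\end{equation}
For $T\geq1$ we choose $r=(a+4)T$, which is allowed once $n$ is large depending on $T$. The right side is then at most $\sum_kg(T^2+c'k^{2/d})$, which tends to zero as $T\to\infty$. By Lemma~\ref{g},
\begin{equation}\label{eq:low}
\lim_{n\to\infty}\int_{-\infty}^{-E}e^{T_0\sqrt{|\lambda+E|}}\,\xi_n(\lambda)\,d\lambda=0\qquad\text{for every } T_0>0\,.
\end{equation}

\emph{Step 3. An $L^q$ bound.} Let $q=\max\{2,2/\gamma\}$, and let $s_k$ be the singular values of $g(A_n)-g(A_n')$. By \eqref{eq:exact} with $r=a+4$ and by \eqref{eq:weyl}, they decay faster than any power of $k$, uniformly in $n$.

Pass from $g(A_n')$ to $g(A_n)$ by adding the rank-one terms in the spectral decomposition of the difference, one at a time. The $k$-th term changes the number of eigenvalues above $z>0$ by at most one. The integral over $z$ of the modulus of this change is at most $s_k$, so its $L^q$ norm is at most $s_k^{1/q}$. Since $g$ is strictly decreasing, the total change at $z=g(\lambda+E)$ is $\xi_n(\lambda)$ for almost every $\lambda$. Minkowski's inequality and Fatou's lemma yield
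\begin{equation}\label{eq:lq}
\Big(\int_\R\xi_n(\lambda)^q\,\varphi(\lambda+E)\,d\lambda\Big)^{1/q}\leq\sum_ks_k^{1/q}\leq C\,.
\end{equation}
By H\"older's inequality, $\int_{-\delta}^0|\lambda|^{\gamma-1}\xi_n\,d\lambda\leq C\delta^{\gamma-1/q}\leq C\delta^{\gamma/2}$. In view of \eqref{eq:box}, this proves (ii).

\emph{Step 4. The limit.} By \eqref{eq:lq}, every subsequence of $(\xi_n)$ has a further subsequence that converges weakly in $L^q_{\loc}(\R)$. Let $\xi$ be such a limit. By \eqref{eq:low} it vanishes below $-E$. Since $|\lambda|^{\gamma-1}\in L^{q'}_{\loc}$, we deduce from \eqref{eq:box} and \eqref{eq:low} that along this subsequence
$$
\cS[V_n]-\cS[V_n']\to\gamma\int_{-E}^0|\lambda|^{\gamma-1}\xi(\lambda)\,d\lambda\,.
$$
It remains to show that $\xi$ is determined by $V$ and $V'$. When comparing two sequences we may use the same $E$ for both.

By \eqref{eq:high} and \eqref{eq:low}, the left side of \eqref{eq:trace} converges to $-\int h'(\lambda+E)\xi\,d\lambda$. The embedding $H^1_0(B_r)\subset L^{2p'}(B_r)$ is compact and $V_n\to V$ weakly in $L^p(B_r)$. Therefore $\int(V_n-V)|u|^2\to0$ uniformly on the unit ball of $H^1_0(B_r)$, and each eigenvalue of $A_{n,r}$ converges. Using \eqref{eq:weyl} for domination, we obtain
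$$
-\int_{-E}^\infty h'(\lambda+E)\,\xi(\lambda)\,d\lambda=\Tr h(H_{V,B_r}+E)-\Tr h(H_{V',B_r}+E)\,.
$$
If $\tilde\xi$ is another limit, it follows that
$$
\int_0^\infty G'(k)\,(\xi-\tilde\xi)(k^2-E)\,dk=0
$$
for all $G(k)=h(k^2)$ with $h\in\bigcup_T\cE_T$. By density and \eqref{eq:high} this extends to all even Schwartz functions $G$. Every function in $C_c^\infty(0,\infty)$ is the restriction of such a $G'$. Hence $\xi=\tilde\xi$, which proves (i). \qed

\section{The choice of a scale}\label{sec:conc}

We bound $\cS[U]$ by a sum over dyadic cubes, using the bracketing method of Rozenblum \cite{Ro}; see also \cite{NW}. Let $\ell_Q$ and $x_Q$ be the side length and the center of a dyadic cube $Q$. We call $Q$ \emph{heavy} if
$$
\ell_Q^{2\gamma}\int_QU^p\,dx\geq\kappa\,,
$$
and \emph{light} otherwise. By scaling and the Sobolev and Poincar\'e inequalities, we can fix $\kappa=\kappa(\gamma,d)>0$ so that on a light cube the Neumann realization of $-\Delta-U$ is bounded below by $-\ell_Q^{-2}$ and is non-negative on functions of mean zero. It then has at most one negative eigenvalue. Since $U\in L^p$ and $\gamma>0$, the side lengths of heavy cubes are bounded away from zero.

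\begin{lemma}\label{heavy}
We have $\cS[U]\leq2^d4^\gamma\sum_{Q\ \mathrm{heavy}}\ell_Q^{-2\gamma}$.
\end{lemma}

\begin{proof}
Given $\mu>0$, partition $\R^d$ into dyadic cubes of side length $\ell\in[\mu^{-1/2},2\mu^{-1/2})$. Subdivide heavy cubes repeatedly until all cubes are light, and impose Neumann conditions. The cubes of side length $\ell$ that remain have no eigenvalue below $-\mu$. Each of the others has at most one, and is a child of a heavy cube. Thus
$$
N(-\mu,H_U)\leq2^d\,\#\{Q\text{ heavy}:\ \mu<4\ell_Q^{-2}\}\,.
$$
Integration against $\gamma\mu^{\gamma-1}d\mu$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{select}]
Call a heavy cube $Q$ \emph{extremal} if no smaller heavy cube has its center within distance $R\ell_Q$ of $x_Q$. From a heavy cube $Q$ that is not extremal we pass to such a smaller cube, and we repeat this step. After finitely many steps we reach an extremal cube $Q^*$ with $\ell_{Q^*}\leq\ell_Q$ and $|x_Q-x_{Q^*}|\leq2R\ell_Q$. For each $k\geq0$, at most $(5R)^d$ cubes of side length $2^k\ell_{Q^*}$ lead to a given $Q^*$. Since $\sum_k2^{-2\gamma k}<\infty$, Lemma~\ref{heavy} gives
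\begin{equation}\label{eq:extremal}
\cS[U]\leq CR^d\sum_{Q\ \mathrm{extremal}}\ell_Q^{-2\gamma}\,.
\end{equation}

Let $B_Q=B(x_Q,R\ell_Q/2)$. The balls belonging to two extremal cubes of different sizes are disjoint, for otherwise the larger cube would not be extremal. A point lies in at most $(2R)^d$ balls belonging to cubes of the same size. Hence
$$
\sum_{Q\ \mathrm{extremal}}\int_{B_Q}f\leq(2R)^d\int f\,.
$$
Comparing with \eqref{eq:extremal}, we find an extremal $Q$ with
$$
\ell_Q^{2\gamma}\int_{B_Q}f\leq CR^{2d}\,\frac{\int f}{\cS[U]}\,.
$$
Take $b=\ell_Q$ and $y=x_Q$. As $2p-d=2\gamma$, this is the third assertion. The first holds because $Q$ is heavy. The second holds because all dyadic cubes of side length $\ell_Q/2$ with center in $B(x_Q,R\ell_Q)$ are light.
\end{proof}

\section{The Euler--Lagrange equation}\label{sec:el}

\subsection{Local spectral measures}

Potentials $V\in\cX$ belong to the Kato class, so $e^{-H_V}$ is bounded from $L^2$ to $L^\infty$ \cite[Thm.~B.1.1]{Si}. Let $F\geq0$ be locally bounded and vanish on a right half-line. Then $F(H_V)^{1/2}$ is also bounded from $L^2$ to $L^\infty$. It therefore has a kernel $k$ for which
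$$
F(H_V)(x,x):=\int|k(x,y)|^2\,dy
$$
is a bounded function. For $\delta>0$ fix a smooth $0\leq\theta_\delta\leq1$ that equals $1$ on $(-\infty,-2\delta]$ and $0$ on $[-\delta,\infty)$. Put
$$
F_\delta(\lambda)=|\lambda|^{\gamma-1}\theta_\delta(\lambda)\,,\qquad\rho_{V,\delta}(x)=F_\delta(H_V)(x,x)\,.
$$
By definition, $\rho_V$ is the increasing limit of $\rho_{V,\delta}$ as $\delta=2^{-j}\to0$.

Let $\zeta\geq0$ be bounded and supported in $B_a$. For Borel sets $I\subset\R$ define
$$
\nu_V(I)=\Tr\big(\sqrt\zeta\,\1_I(H_V)\sqrt\zeta\big)\,,
$$
so that $\int_{(-\infty,0)}|\lambda|^{\gamma-1}d\nu_V=\int\zeta\rho_V\,dx$.

\begin{lemma}\label{measures}
Let $V_n\to V$ in $L^p_{\loc}$, and let all $V_n$ satisfy \eqref{eq:M} with the same $M$. Then the measures $\nu_{V_n}$ are supported in $[-E,\infty)$, satisfy
\begin{equation}\label{eq:nubound}
\nu_{V_n}([-E,-E+\Lambda])\leq C_{M,\zeta}\,\Lambda^{d/2}\qquad\text{for }\Lambda\geq1\,,
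\end{equation}
and converge vaguely to $\nu_V$.
\end{lemma}

\begin{proof}
For $h\in\cE_T$ and $r>a+T$, identity \eqref{eq:fps} gives
$$
\int h(\lambda+E)\,d\nu_{V_n}=\Tr\big(\zeta\,h(H_{V_n,B_r}+E)\big)\,.
$$
With $h(s)=g(s/\Lambda)$, $r=a+2$ and \eqref{eq:weyl} we obtain \eqref{eq:nubound}. For general $h$, the operators $h(H_{V_n,B_r}+E)$ converge in norm and, by \eqref{eq:weyl}, in trace norm. Finally, for $F\in C_c^\infty(\R)$ we approximate $F(k^2-E)$ in the Schwartz topology by functions $h(k^2)$ and use \eqref{eq:nubound}.
\end{proof}

The next lemma controls the eigenvalues close to zero when the potential is decreased.

\begin{lemma}\label{window}
Let $V\in L^p(\R^d)$ and $s,\delta>0$. Then
$$
\int_{-2\delta}^{-\delta}\big(N(\lambda,H_V)-N(\lambda,H_V+s\zeta)\big)\,d\lambda\leq8s\delta\int_{(-\infty,-\delta]}\frac{d\nu_V(\lambda)}{|\lambda|}\,.
$$
\end{lemma}

\begin{proof}
Let $P_1$ and $P_2$ be the spectral projections of $H_V$ for $[-4\delta,-\delta]$ and $(-\infty,-4\delta)$. They have finite rank. On their ranges put $H_i=P_iH_VP_i$ and $K_i=sP_i\zeta P_i$. The compression of $s\zeta$ to the range of $P_1+P_2$ is at most $2K_1\oplus2K_2$. By the min-max principle, the integrand is therefore at most
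$$
\sum_{i=1}^2\big(N(\lambda,H_i)-N(\lambda,H_i+2K_i)\big)\,.
$$
The integral of the first term over $\R$ equals $2\Tr K_1\leq8\delta\Tr|H_1|^{-1}K_1$.

The second term is the dimension of the spectral subspace where $H_2+2K_2\geq\lambda$. For $u$ in this subspace, $\langle u,2K_2u\rangle\geq\langle u,(|H_2|-2\delta)u\rangle\geq\frac12\langle u,|H_2|u\rangle$. Its dimension is thus at most $4\Tr|H_2|^{-1}K_2$. Integrating over an interval of length $\delta$ and adding the two bounds proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{euler}}

\emph{Step 1. The upper bound.} For $|s|\leq1$ with $V+s\zeta\geq0$, and for $R>a$, let
$$
\xi_{R,s}(\lambda)=N(\lambda,H_{V_R+s\zeta})-N(\lambda,H_{V_R})\,.
$$
This function has the sign of $s$. Condition \eqref{eq:def} implies that, as $s\to0$,
\begin{equation}\label{eq:first}
\lim_{R\to\infty}\gamma\int_{-\infty}^0|\lambda|^{\gamma-1}\xi_{R,s}\,d\lambda\leq p\,(Ls+\epsilon|s|)\int V^{p-1}\zeta\,dx+o(s)\,.
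\end{equation}
Only finitely many eigenvalues lie in the support of $F_\delta$, and first-order perturbation theory gives
$$
\int F_\delta\,\xi_{R,s}\,d\lambda=\int_0^s\Big(\int F_\delta\,d\nu_{V_R+t\zeta}\Big)dt\,.
$$
We use Lemma~\ref{measures} first for $R\to\infty$ and then for $t\to0$. For fixed $\delta$ this yields
\begin{equation}\label{eq:smooth}
\lim_{R\to\infty}\int F_\delta\,\xi_{R,s}\,d\lambda=s\int\zeta\rho_{V,\delta}\,dx+o(s)\,.
\end{equation}
Letting $s\downarrow0$ in \eqref{eq:first} and \eqref{eq:smooth}, and then $\delta\to0$, we get $\gamma\int\zeta\rho_V\leq p(L+\epsilon)\int V^{p-1}\zeta$. This is the upper bound in \eqref{eq:eleps}. In particular, $|\lambda|^{\gamma-1}$ is $\nu_V$-integrable on $(-\infty,0)$.

\emph{Step 2. The lower bound.} Assume in addition that $\zeta\leq V$, and let $-1\leq s<0$. Put $\delta_j=2^{-j}\delta$. We apply Lemma~\ref{window} to $V_R$ on the intervals $[-2\delta_j,-\delta_j]$, $0\leq j\leq J$, and Theorem~\ref{local}(ii) on $[-\delta_J,0)$. The function $|\lambda|^{-1}\1_{[-E,-\delta_j]}$ is upper semicontinuous, so Lemma~\ref{measures} gives
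$$
\limsup_{R\to\infty}\int_{-2\delta}^0|\lambda|^{\gamma-1}|\xi_{R,s}|\,d\lambda\leq C|s|\sum_{j=0}^J\delta_j^\gamma\int_{(-\infty,-\delta_j]}\frac{d\nu_V}{|\lambda|}+C\delta_J^{\gamma/2}\,.
$$
Letting $J\to\infty$ and summing the geometric series, we bound the left side by $C|s|\,\omega(\delta)$, where
$$
\omega(\delta)=\int_{(-\infty,0)}\frac{\min\{|\lambda|,\delta\}^\gamma}{|\lambda|}\,d\nu_V(\lambda)\,.
$$
By Step 1 and dominated convergence, $\omega(\delta)\to0$ as $\delta\to0$. We combine this bound with \eqref{eq:first} and \eqref{eq:smooth}, divide by $|s|$ and let $s\uparrow0$. The result is
$$
p(L-\epsilon)\int V^{p-1}\zeta\,dx\leq\gamma\int\zeta\rho_{V,\delta}\,dx+C\omega(\delta)\,.
$$
As $\delta\to0$ we obtain the lower bound in \eqref{eq:eleps} on $\{V>0\}$. Elsewhere it is trivial.

\emph{Step 3. Boundedness.} Let $K=F_\delta(H_V)^{1/2}$ and $u_k=Ke_k$ for a real orthonormal basis $(e_k)$. Then $\sum u_k^2=\rho_{V,\delta}$, and $\sum(H_Vu_k)^2$ is bounded. Moreover,
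$$
\sum_ku_k\,H_Vu_k=-\big(|H_V|F_\delta(H_V)\big)(x,x)\leq0\,.
$$
Summing the inequalities $-\Delta u_k^2\leq2u_kH_Vu_k+2Vu_k^2$, we find $-\Delta\rho_{V,\delta}\leq2V\rho_{V,\delta}$ in the sense of distributions. Let $G_\mu$ be the kernel of $(-\Delta+\mu)^{-1}$. Since $\rho_{V,\delta}$ is bounded, it follows that
$$
\rho_{V,\delta}\leq G_\mu*\big((2V+\mu)\rho_{V,\delta}\big)\,.
$$
The kernel $G_\mu$ lies in $L^{p'}$, decays exponentially and decreases to zero as $\mu\to\infty$. We can therefore fix $\mu$ with $\|G_\mu*V\|_\infty\leq\frac14$. By Step 1, $\rho_{V,\delta}^{1/p}\leq C(1+V)$. Thus
$$
\|\rho_{V,\delta}\|_\infty\leq2\mu\|G_\mu*\rho_{V,\delta}\|_\infty\leq C\|\rho_{V,\delta}\|_\infty^{1-1/p}\,,
$$
with $C$ independent of $\delta$. Hence $\rho_V$ is bounded, and by Step 2 so is $V$.

\emph{Step 4. Lipschitz continuity.} If $\|f\|_2=1$, then $u=Kf$ satisfies $|u|\leq\sqrt{\rho_V}$ and $|H_Vu|\leq E\sqrt{\rho_V}$. So $u$ and $\Delta u$ are bounded uniformly in $f$ and $\delta$, and consequently so is $\nabla u$. The function $\sqrt{\rho_V}$ is the supremum of the functions $|u|$ over $\delta=2^{-j}$ and over a countable dense set of unit vectors $f$. It is therefore Lipschitz continuous. \qed

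\section{Restriction to balls and consequences for the constants}\label{sec:balls}

\subsection{Completion of the proof of Theorem \ref{exist}}

The following lemma turns an optimal potential into compactly supported ones with an explicit error.

\begin{lemma}\label{cut}
Let $W\in\mathcal M$. There is a $C$ such that for all large $R$ there are $r\in[R,2R]$ and a potential $U$ with $0\leq U\leq C\1_{B_{2R}}$, $U=W$ on $B_r$, and
\begin{equation}\label{eq:cut}
\cD[U]+\int_{B_r^c}U^p\,dx\leq CR^{-\gamma/p}\ln R\,\int_{B_r}W^p\,dx\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $m(r)=\int_{B_r}W^p$, $J=\lfloor R^{\gamma/p}\rfloor$ and $w=R/J\geq1$. Since $W$ is bounded and nonzero, $m(2R)/m(R)\leq CR^d$. Hence one of the radii $r=R+jw$, $0\leq j<J$, satisfies
$$
m(r+w)\leq(CR^d)^{1/J}m(r)\leq\big(1+CJ^{-1}\ln R\big)\,m(r)\,.
$$
Let $Y=B_{r+w}\setminus B_r$ and $Z=(\pi/2w)^2\1_Y$. Choose radial Lipschitz functions with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_1|^2+|\nabla\chi_2|^2=Z$, where $\chi_1=1$ on $B_r$ and $\chi_1=0$ outside $B_{r+w}$. Put
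$$
U=(W+Z)\1_{B_{r+w}}\,,\qquad W'=(W+Z)\1_{B_r^c}\,.
$$
For $\varrho>2R$ the IMS localization formula reads
$$
\langle u,H_{W_\varrho}u\rangle=\langle\chi_1u,H_U\chi_1u\rangle+\langle\chi_2u,H_{W'_\varrho}\chi_2u\rangle\,.
$$
By the min-max principle, $\cS[W_\varrho]\leq\cS[U]+\cS[W'_\varrho]$, and therefore
$$
\cD[U]+\cD[W'_\varrho]-\cD[W_\varrho]\leq2L\int_Y(W+Z)^p\,dx\,.
$$
Let $\varrho\to\infty$ and use the optimality of $W$. The left side of \eqref{eq:cut} is then at most
$$
(2L+1)\int_Y(W+Z)^p\,dx\leq C\big(m(r+w)-m(r)+R^{d-1}w^{1-2p}\big)\,.
$$
Finally, $R^{d-1}w^{1-2p}=R^{-2\gamma}J^{2p-1}\leq R^{-\gamma/p}$, and $m(r)$ is bounded away from zero.
\end{proof}

By \eqref{eq:cut}, we have $\cS[U]/\int U^p\to L$ and $\|U-W_r\|_p/\|U\|_p\to0$ as $R\to\infty$. We dilate so that $\|U\|_p=1$ and apply Lemma~\ref{cont}. This gives \eqref{eq:attain} and completes the proof of Theorem~\ref{exist}.

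\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{kind}]
Suppose that $\1_{(-\infty,0)}(H_W)$ has finite rank. Then $\rho_W\in L^1$, and so $W\in L^p$ by \eqref{eq:el} and boundedness. By Remark~\ref{usual}, $W$ gives equality in \eqref{eq:lt} with finitely many negative eigenvalues. For $p>2$ this is impossible by \cite{FGL1}.

A constant potential satisfies $\gamma\rho_W=pL^{\cl}_{\gamma,d}W^{p-1}$. By \eqref{eq:el} it can be optimal only if $L_{\gamma,d}=L^{\cl}_{\gamma,d}$, which fails for $\gamma<1$ by \cite{HR}. This proves (i).

Part (ii) follows from the same observation and \eqref{eq:el}, with $c=\frac52L_{1,3}$, since $\frac52L^{\cl}_{1,3}=1/(6\pi^2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{constants}]
Fix $W\in\mathcal M$ and let $U$ be as in Lemma~\ref{cut}. By Neumann bracketing, $H_U$ has at most $C_0R^d$ negative eigenvalues. With $R=(N/C_0)^{1/d}$ we get $L^{(N)}_{\gamma,d}\geq L-\cD[U]/\int U^p$ for large $N$. Thus (ii) follows from \eqref{eq:cut}.

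For (i), write $\mathcal R(\beta)=L_{\beta,d}/L^{\cl}_{\beta,d}$. Suppose that $\mathcal R(\alpha)=\mathcal R(\gamma)=:\mathcal R$ for some admissible exponent $\alpha<\gamma$. We have to show that $\mathcal R=1$. The function
$$
e(t)=L_{\alpha,d}\int(U-t)_+^{\alpha+d/2}\,dx-\Tr(H_U+t)_-^\alpha\,,\qquad t\geq0\,,
$$
is non-negative and vanishes for $t\geq\|U\|_\infty$. The computation of Aizenman and Lieb gives, for every $\beta>\alpha$,
$$
\mathcal R\,L^{\cl}_{\beta,d}\int U^{\beta+d/2}\,dx-\Tr(H_U)_-^\beta=\frac{\Gamma(\beta+1)}{\Gamma(\alpha+1)\Gamma(\beta-\alpha)}\int_0^\infty t^{\beta-\alpha-1}e(t)\,dt\,.
$$
For $\beta=\gamma$ the left side is $\cD[U]$. Now let $\beta=\gamma+\eta$ with $\eta=\gamma/(2d)$. Since $\|U\|_\infty$ is bounded independently of $R$, the right side is at most $C\cD[U]$. On the other hand, by H\"older's inequality on $B_{2R}$,
$$
\int U^{p+\eta}\,dx\geq|B_{2R}|^{-\eta/p}\Big(\int U^p\,dx\Big)^{1+\eta/p}\geq c\,R^{-\gamma/(2p)}\int U^p\,dx\,.
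$$
Together with \eqref{eq:cut} this gives
$$
\frac{\Tr(H_U)_-^\beta}{\int U^{\beta+d/2}\,dx}\geq\mathcal R\,L^{\cl}_{\beta,d}-CR^{-\gamma/(2p)}\ln R\,.
$$
Letting $R\to\infty$ we obtain $\mathcal R(\beta)\geq\mathcal R$, and equality holds by monotonicity.

We have thus replaced $\gamma$ by $\gamma(1+\frac1{2d})$. After finitely many repetitions the exponent exceeds $3/2$, where the ratio equals $1$ by \cite{LW}. Hence $\mathcal R=1$.
\end{proof}

\end{document}
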